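\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\bH}{\mathbf H}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dv}{div}

\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Def}[The]{Definition}
\newtheorem{Ass}[The]{Assumption}
\theoremstyle{definition}
\newtheorem{Rem}[The]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Sampling linear extensions in nearly quadratic time using velocity-jump processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

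\begin{abstract}
We prove two results that hold for every partial order on $n$ elements: i) a uniform linear extension can be sampled, within total variation distance $\eps$, in $O(n^2\log(n/\eps))$ operations; ii) the number of linear extensions can be estimated within a factor $e^{\eps}$ in $O(n^3\eps^{-2}\log^{9/2}(n/\eps))$ operations. The best earlier bounds known to us, which go back to Bubley and Dyer, are of order $n^3$ and $n^5\eps^{-2}$ up to logarithms. The exponent $2$ is optimal when the order is given by its matrix. The sampler is a system of $n$ identical oscillators in which comparable particles collide. Every force that distinguishes the particles is delivered by Gaussian velocity jumps. This keeps the number of collisions nearly quadratic from any initial condition, while the relative entropy decays at a universal rate.
\end{abstract}

\tableofcontents

\section{Introduction}

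A linear extension of a partial order $P=(\{1,\dots,n\},\prec)$ is a total order that contains $\prec$. Equivalently, it is a topological sorting of a directed acyclic graph. Computing the number $e(P)$ of linear extensions is $\#P$-complete \cite{BW}. Since $e(P)/n!$ is the volume of a polytope, it can be approximated in polynomial time \cite{DFK}, and sampling linear extensions has been a standard test for Markov chain methods since the works of Matthews \cite{Mat} and of Karzanov and Khachiyan \cite{KK}.

The usual chain picks two consecutive elements and exchanges them if they are incomparable. Bubley and Dyer \cite{BD} proved in 1999 that a weighted version mixes in $O(n^3\log n)$ steps. Wilson \cite{Wil} obtained the same bound for the unweighted chain and showed that it is sharp. Huber \cite{Hub} gave a perfect sampler with the same expected cost. Faster methods exist for special classes of orders, see for instance \cite{Hub2}, but to our knowledge no sampler valid for all orders was known to be subcubic. Ayyer, Schilling and Thi\'ery \cite{AST} conjectured that a random-to-random shuffle of linear extensions mixes in $O(n\log n)$ steps. Each step takes $O(n)$ operations, so this would give a cost $O(n^2\log n)$.

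For counting, the cubic samplers lead to a worst-case cost $n^5\eps^{-2}$ up to logarithms \cite{BD,BGHP}; see \cite{TK} for a comparison of methods. General volume algorithms now need about $n^3\eps^{-2}$ membership queries, rounding included \cite{CV,LPST}. A query to the polytope of $P$ may cost $n^2$ operations, which gives the exponent $5$ again.

\bigskip

The cubic cost reflects a diffusive motion: each element needs $n^2$ exchanges to travel a distance $n$. It is natural to give the elements a velocity, as in \cite{DHN}, but two difficulties arise. First, the convergence has to be proved from a cold start. The $L^2$ estimates for reflected kinetic dynamics \cite{EL} lose a factor $\log e(P)$ there, which can be of order $n\log n$ and cancels the gain. Second, the cost of a billiard is its number of collisions. This number is easy to bound at equilibrium, and much less so far from it.

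\bigskip

We overcome both difficulties and reach the cost $O(n^2\log(n/\eps))$ for every order (Theorem~\ref{th:uniform}). We also sample in nearly quadratic time when each element carries its own convex Lipschitz weight (Theorem~\ref{th:weighted}), and we deduce a counting algorithm of cost $n^3\eps^{-2}$ up to logarithms (Theorem~\ref{th:count}).

The construction follows the factorization strategy of Monmarch\'e, Rousset and Zitt \cite{MRZ}. They split the force of a kinetic sampler into parts that are treated by different mechanisms, and they introduce Gaussian velocity jumps which imitate a Hamiltonian force with no time discretization. We use this freedom to preserve a symmetry. The deterministic flow keeps only the harmonic force, which is the same for all particles. A collision is then an exchange of labels between two sinusoids, and two sinusoids cross only once per half-period. The weights would break this symmetry if they were part of the flow. Treated by the jumps of \cite{MRZ}, they only add about $n$ crossings per jump. The uniform sampler needs collisions and refreshments alone; the Gaussian jumps serve for weights and for counting.

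Several other ingredients are borrowed. Exact Hamiltonian dynamics for truncated Gaussian laws is due to Pakman and Paninski \cite{PP}, and the exchange of labels is classical for colliding particles on a line \cite{Har}. The convergence proof uses the entropy with an optimal transport corrector introduced by Lu \cite{Lu} for the Langevin diffusion. Monmarch\'e and Wang \cite{MW} extended it to randomized Hamiltonian Monte Carlo, and showed that uniform entropy contraction fails for the bouncy particle and zig-zag samplers. Our contributions are the use of these tools for partial orders, with a bound on the work that needs no warm start; an entropy estimate for a saturated version of the jumps of \cite{MRZ}; and a reduction from counting to sampling in which all forces stay of size $O(\sqrt{\log(n/\eps)})$.

The results have the following limits. Our samples are approximate, unlike those of \cite{Hub}, and we do not prove the conjecture of \cite{AST}, which concerns another chain. The quadratic lower bound is elementary and does not apply to sparse orders given by adjacency lists. We do not claim that the exponent $3$ is optimal for counting.

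\bigskip

Section~\ref{sec:process} defines the process. Section~\ref{sec:hypo} proves its convergence in relative entropy (Theorem~\ref{th:hypo}). Simulation and the sampling theorems are in Section~\ref{sec:simu}, and counting is in Section~\ref{sec:count}. The proof of a general inequality for free transport, Lemma~\ref{lem:free}, is deferred to Section~\ref{sec:supp}.

\section{Kinetic samplers on the order cone}\label{sec:process}

\subsection{General setting}

Throughout, $n\geq2$. The order is given by the adjacency matrix of any directed acyclic graph whose transitive closure is $\prec$. Costs are counted in the real-number model: arithmetic operations, comparisons, elementary functions, and uniform or Gaussian draws have unit cost. See Remark~\ref{rem:bits} for finite precision.

Let $\gamma$ be the standard Gaussian law on $\R^n$, and let
\[
K=\{x\in\R^n:\ x_i\leq x_j\text{ whenever } i\prec j\}.
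\]
The ordering of the coordinates of a standard Gaussian vector is uniform and independent of their unordered values. This has three consequences:
\begin{itemize}
\item $\gamma(K)=e(P)/n!$;
\item under $\gamma(\cdot\,|K)$, the ordering of the coordinates is a uniform linear extension;
\item a symmetric function of the coordinates has the same law under $\gamma(\cdot\,|K)$ as under $\gamma$.
\end{itemize}

More generally, let $f_1,\dots,f_n\in\mathcal C^1(\R)$ be convex functions with $|f_i'|\leq G$, whose derivatives can be evaluated at unit cost. Put $f(x)=\sum_if_i(x_i)$. The target is
\begin{equation}\label{eq:target}
\nu(\dd x)\propto \one_K(x)\,e^{-|x|^2/2-f(x)}\,\dd x,\qquad \pi=\nu\otimes\gamma .
\end{equation}
We call $f=0$ the \emph{uniform case}.

\subsection{Velocity jumps}

For a saturation level $M\geq1$, define
\[
\zeta(s)=\log\frac{1+e^{s-M}}{1+e^{-s-M}},\qquad m(s)=s-\zeta(s).
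\]
We have $\zeta'(s)=(1+e^{M-s})^{-1}+(1+e^{M+s})^{-1}\in(0,1)$. Thus $\zeta$ and $m$ are odd and increasing, and $|m|\leq M$. Moreover $|\zeta''|\leq\zeta'$, so that
\begin{equation}\label{eq:zeta}
\zeta'(s)\leq2e^{|s|-M},\qquad \zeta'(s')\leq e^{|s-s'|}\zeta'(s),\qquad
\zeta'(s)\leq2|\zeta(s)|\ \text{ if }|s|\geq1 .
\end{equation}
The last inequality follows by integrating the second over $[|s|-1,|s|]$.

For $|\sigma|\leq1/(4M)$, let $g_\sigma$ be the centered Gaussian density of variance $1-\sigma^2$, and set
\[
p_\sigma(s,w)=w\,g_\sigma\big(w-\sigma m(s)\big),\qquad s\in\R,\ w>0 .
\]
Given a rate $\lambda\geq4GM$, write $\sigma_i=f_i'(x_i)/\lambda$ and
\begin{equation}\label{eq:Fi}
\mathcal F_i\varphi(x,v)=\lambda\int_0^\infty\big(\varphi(x,v-2\sigma_iw\,e_i)-\varphi(x,v)\big)\,p_{\sigma_i}(v_i,w)\,\dd w ,
\end{equation}
where $(e_i)$ is the canonical basis.

\begin{Rem}
If $m(s)$ is replaced by $s$, then \eqref{eq:Fi} is the Gaussian jump operator of \cite[Section~3]{MRZ} for the vector field $f_i'(x_i)e_i$, with time-step parameter $|\sigma_i|/\sqrt{1-\sigma_i^2}$. Saturation makes the jump rate bounded and is used in Lemma~\ref{lem:jump}. Its price is an error that is exponentially small in $M$.
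\end{Rem}

\begin{Def}[The process]\label{def:process}
The process $(X_t,V_t)\in K\times\R^n$ follows the rotation $\dot x=v$, $\dot v=-x$, interrupted by three kinds of events.
\begin{itemize}
\item \emph{Collisions}: when $x_i=x_j$ for a comparable pair, $v_i$ and $v_j$ are exchanged.
\item \emph{Refreshments}: at rate $1$, the whole vector $v$ is drawn anew from $\gamma$.
\item \emph{Jumps}, with generator $\sum_i\mathcal F_i$. They are omitted in the uniform case.
\end{itemize}
\end{Def}

\subsection{Collisions}

For $(x,v)\in K\times\R^n$, consider the $n$ curves $y_a(r)=x_a\cos r+v_a\sin r$. We say that $(x,v)$ is \emph{generic for the time $t$} if these curves take distinct values at times $0$ and $t$, and if at most one pair of them meets at any given time. Two pairs can meet simultaneously only if the corresponding vectors $(x_a-x_b,v_a-v_b)$ are parallel. Hence, for each $t$, almost every point is generic.

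\begin{Lem}[Exchange of labels]\label{lem:labels}
Let $(x,v)$ be generic for the time $t$. Put the label $i$ on the curve $y_i$. Whenever two curves cross, exchange their labels if these are joined by an arc of the input graph. Then, in the absence of refreshments and jumps, particle $i$ follows the curve that carries the label $i$ on $[0,t]$. All crossings are transversal, and two curves cross at most once in a time interval of length $1$.
\end{Lem}

\begin{proof}
Exchanging the velocities of two particles at the same position is the same as exchanging their curves. Suppose that $i\prec j$ meet. No $k$ satisfies $i\prec k\prec j$, since otherwise three curves would meet. So $(i,j)$ is a covering relation, and it is an arc of every graph that generates $\prec$. Finally, $y_a-y_b$ is a nonzero sinusoid, whose zeros are simple and a half-period apart.
\end{proof}

At a fixed time, the flow with collisions is therefore given piecewise by finitely many linear isometries, and it preserves absolute continuity. Refreshments and jumps also preserve it, and they occur at a bounded rate. The process is thus well defined for every absolutely continuous initial law.

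\section{Hypocoercivity}\label{sec:hypo}

We write $\KL$ for the relative entropy and $S(q)=-\int q\log q$ for the entropy of a density. The universal constants $M_0,C_0\geq1$ are those of Lemma~\ref{lem:jump} below.

\begin{Ass}\label{ass}
The parameters satisfy $M\geq M_0$ and $\lambda\geq\max(4GM,C_0G^2)$.
\end{Ass}

\begin{The}[Exponential decay of the entropy]\label{th:hypo}
Under Assumption~\ref{ass}, if $\KL(\mu_0|\pi)<\infty$, the law $\mu_t$ of the process satisfies
\begin{equation}\label{eq:decay}
\KL(\mu_t|\pi)\leq2e^{-t/6}\,\KL(\mu_0|\pi)+8ne^{-M},\qquad t\geq0 .
\end{equation}
In the uniform case there is no assumption, and the last term is absent.
\end{The}

We first prove the analogous statement without walls.

\begin{The}\label{th:soft}
Let $U=U_0+f$, where $U_0-|\cdot|^2/2$ is convex and $\nabla U_0$ is Lipschitz on $\R^n$. Consider the flow $\dot x=v$, $\dot v=-\nabla U_0(x)$, with the refreshments and jumps of Definition~\ref{def:process}. Then the conclusion of Theorem~\ref{th:hypo} holds for $\nu\propto e^{-U}$ and $\pi=\nu\otimes\gamma$.
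\end{The}

\begin{Rem}
For $f=0$ and smooth $U_0$, this is the convex case of \cite[Theorem~1]{MW}, up to the constants. What matters here is that the estimate tolerates the jumps and does not involve the Lipschitz constant of $\nabla U_0$.
\end{Rem}

Until the end of the proof of Theorem~\ref{th:soft}, $\nu$ and $\pi$ are as in that theorem. A law $\mu$ then has finite relative entropy if and only if it has a density with finite second moment and finite entropy. For such a law, let $(X,V)\sim\mu$, let $q$ be the law of $X$, and let $Y=T(X)$, where $T$ is the Brenier map from $q$ to $\nu$. Set
\begin{gather*}
H=\KL(\mu|\pi)=H_x+H_v,\qquad H_x=\KL(q|\nu),\qquad H_v=\KL(\mu|q\otimes\gamma),\\
D=\tfrac12\E|X-Y|^2,\qquad J=\E[V\cdot(X-Y)],\qquad \bH=H+\tfrac14(J+D).
\end{gather*}
The term $J$ is the corrector of \cite{Lu}. Talagrand's inequality \cite{BL} states that $W_2^2(\cdot,\rho)\leq2\KL(\cdot|\rho)$ whenever $-\log\rho-|\cdot|^2/2$ is convex. Applied to $\nu$, it gives $D\leq H_x$. Applied to $\gamma$ conditionally on $X$, it gives $\E|\E[V|X]|^2\leq2H_v$. Hence $|J|\leq H_v+D$, and
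\begin{equation}\label{eq:equiv}
\tfrac34H\leq\bH\leq\tfrac32H .
\end{equation}

The effect of free transport is described by the next lemma, proved in Section~\ref{sec:supp}.

\begin{Lem}[Free transport]\label{lem:free}
Suppose that $H<\infty$, and evaluate the quantities above at the law of $(X+rV,V)$. For $s<t$,
\[
D(t)-D(s)=\int_s^tJ(r)\,\dd r,\qquad J(t)-J(s)\leq\int_s^t\big(2H_v(r)+S(q_r)-S(\nu)\big)\dd r .
\]
\end{Lem}

To treat the jumps, we compare them with a kernel that runs backwards in time. For $b\in\R$, let $\tau=b\one_{|b|\leq M}$ and
\[
\hat p_\sigma(s,w)=w\,g_\sigma\big(w+\sigma(m(s)+\tau)\big),\qquad w>0 .
\]
Let $\Lambda(s)$ and $\hat\Lambda(s)$ be the integrals of $p_\sigma(s,\cdot)$ and $\hat p_\sigma(s,\cdot)$. Both are at most $1/2+1/\sqrt{2\pi}<1$. With $s'=s-2\sigma w$, define
\[
\mathcal E=\int_0^\infty p_\sigma(s,w)\Big[\log\frac{p_\sigma(s,w)}{\hat p_\sigma(s',w)}+\frac{s'^2-s^2}2+b(s'-s)\Big]\dd w+\hat\Lambda(s)-\Lambda(s)+\sigma(s+b).
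\]
This quantity will measure the difference between a jump and a Hamiltonian force.

\begin{Lem}[Cost of a jump]\label{lem:jump}
There are universal constants $M_0,C_0$ such that, for $M\geq M_0$, $|\sigma|\leq1/(4M)$ and all $s,b\in\R$,
\[
\mathcal E\leq C_0\sigma^2\big(b^2+e^{-M}\big).
\]
\end{Lem}

\begin{proof}
The quantity $\mathcal E$ vanishes for $\sigma=0$, and is unchanged when $(\sigma,s,b)$ changes sign. We may thus assume $\sigma>0$. Write $c^2=1-\sigma^2$, $m=m(s)$ and $\zeta=\zeta(s)$. In this proof, $w$ is a Gaussian variable of mean $\sigma m$ and variance $c^2$. Put
\[
m_*=m-2\sigma w,\qquad \Delta=\zeta(s)-\zeta(s'),\qquad F=2\E w_+^2-1 .
\]
Then $s'=m_*+\zeta$ and $m(s')=m_*+\Delta$. The identity $(w+\sigma m_*)^2-(w-\sigma m)^2=c^2(m^2-m_*^2)$ shows that the bracket in $\mathcal E$ equals
\[
\frac{\sigma}{c^2}(\Delta+\tau)(w+\sigma m_*)+\frac{\sigma^2}{2c^2}(\Delta+\tau)^2-2\sigma w(\zeta+b).
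\]
The density of $w$ is at most $1$, so Taylor's formula gives
\[
\hat\Lambda(s)-\Lambda(s)=\E(-w-\sigma\tau)_+-\E w_+\leq-\sigma m-\sigma\tau\,\P(w<0)+\sigma^2\tau^2 .
\]
Gaussian integration by parts gives $\E[w_+(w-\sigma m)]=c^2\P(w>0)$, and therefore
\[
c^{-2}\,\E[w_+(w+\sigma m_*)]=F+\P(w<0).
\]
For $w>0$, \eqref{eq:zeta} gives $0\leq\Delta\leq2\sigma we^{2\sigma w}\zeta'(s)$. Since $\zeta'\leq1$, $\sigma\leq 1/4$ and $\sigma|m|\leq1/4$, these estimates combine into
\begin{equation}\label{eq:E}
\mathcal E/\sigma\leq-\zeta F+(\tau-b)F+C_1\sigma\big(\zeta'(s)+\tau^2\big),
\end{equation}
with a universal constant $C_1$.

Next, $F=\sigma^2(m^2-1)+\E[w|w|]$. As a function of the mean $\sigma m\in[-1/4,1/4]$, the last term is odd, and its derivative $2\E|w|$ lies in $[3/2,5/2]$. It follows that
\[
\zeta F\geq\sigma|\zeta|(|m|-1),\qquad |F|\leq3\sigma M .
\]
In particular $(\tau-b)F\leq3\sigma M|b|\one_{|b|>M}\leq3\sigma b^2$.

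In view of \eqref{eq:E}, it remains to bound $C_1\zeta'(s)-|\zeta|(|m|-1)$. Let $s_0=2C_1+2$, and take $M_0$ so large that $\zeta(s_0)\leq1$ for $M\geq M_0$. If $|s|\geq s_0$, then $|m|\geq2C_1+1$, and the expression is nonpositive by \eqref{eq:zeta}. If $|s|\leq s_0$, it is at most $C_1\zeta'(s)+|\zeta|\leq2(C_1+s_0)e^{s_0-M}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:soft}]
We use an approximation in which the mechanisms act one at a time. Fix $h\in(0,1/2]$. The position follows free transport, and the velocity is updated at the rings of independent Poisson clocks:
\begin{itemize}
\item at rate $1/h$, $v$ becomes $v-h\nabla U_0(x)$;
\item at rate $1/h$, $v$ is refreshed with probability $h$;
\item for each $i$, at rate $\lambda/h$, $v_i$ becomes $v_i-2\sigma_iw$. Here $w$ has density $hp_{\sigma_i}(v_i,\cdot)$ on $(0,\infty)$, and equals $0$ with the remaining probability.
\end{itemize}
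Let $\mu_t^h$ be the law of this process \emph{conditionally on the clocks}. In this proof, $C$ and $O(\cdot)$ may depend on $n,U,\lambda,M,\mu_0$ and the time horizon, but not on $h$.

\medskip\noindent\emph{The separate mechanisms.}
Write $b=(X-Y)/4\in\R^n$. Free transport preserves the joint entropy, and $S(q)-S(\nu)=-H_x+\E[U(X)-U(Y)]$. By Lemma~\ref{lem:free}, between rings the increments of $\bH$ are bounded by the time integral of
\begin{equation}\label{eq:a}
\E[V\cdot\nabla U(X)]+\tfrac14\big(2H_v-H_x+\E[U(X)-U(Y)]+J\big).
\end{equation}
A ring changes neither $q$ nor $T$. A ring of the first kind changes $\bH$ by
\begin{equation}\label{eq:b}
-h\,\E[(V+b)\cdot\nabla U_0(X)]+\tfrac12h^2\,\E|\nabla U_0(X)|^2 .
\end{equation}
By convexity of the relative entropy, a ring of the second kind changes $\bH$ by at most
\begin{equation}\label{eq:c}
-h\,(H_v+J/4).
\end{equation}

Consider a ring of the $i$-th jump clock, which turns $(X,V)\sim\mu$ into $(X,V')\sim\mu'$. Let $k(w|x,v)$ be the density of $w$ with respect to the sum of $\delta_0$ and the Lebesgue measure on $(0,\infty)$. Define $\hat k$ in the same way from $\hat p_{\sigma_i}$, with the parameter $b_i(x)$. For fixed $(x,w)$, the map $v\mapsto v'$ is a translation. Hence $(X,V',w)$ has density $\mu(x,v)k(w|x,v)$. Its relative entropy with respect to $\mu'(x,v')\hat k(w|x,v')$ is nonnegative, which means that
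\[
S(\mu)-S(\mu')\leq\E\log\frac{k(w|X,V)}{\hat k(w|X,V')} .
\]
Given $(X,V)$, the event $w=0$ contributes
\[
(1-h\Lambda)\log\frac{1-h\Lambda}{1-h\hat\Lambda}\leq h(\hat\Lambda-\Lambda)+2h^2 .
\]
We add the changes of $\E|V|^2/2$ and of $J/4=\E[b\cdot V]$. The change of $\bH$ is then at most $h\,\E[\mathcal E-\sigma_i(V_i+b_i)]+2h^2$, with $\mathcal E$ evaluated at $(\sigma_i,V_i,b_i)$. Since $C_0\sigma_i^2\leq1/\lambda$, Lemma~\ref{lem:jump} bounds it by
\begin{equation}\label{eq:d}
\frac h\lambda\Big(-\E[(V_i+b_i)f_i'(X_i)]+\E b_i^2+e^{-M}\Big)+2h^2 .
\end{equation}

\medskip\noindent\emph{Summation.}
Multiply \eqref{eq:b}, \eqref{eq:c} and \eqref{eq:d} by the rates of their clocks, and add them to \eqref{eq:a}. Up to a remainder $Ch(1+\E|X|^2)$, the sum is
\[
-\frac{H_v}2-\frac{H_x}4+\frac14\E\big[U(X)-U(Y)-(X-Y)\cdot\nabla U(X)\big]+\frac1{16}\E|X-Y|^2+ne^{-M}.
\]
By strong convexity, the bracket is at most $-|X-Y|^2/2$. Using \eqref{eq:equiv}, the sum is at most
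\begin{equation}\label{eq:sum}
-H/4+ne^{-M}\leq-\bH/6+ne^{-M}.
\end{equation}

We check that these terms are integrable with respect to the clocks. Let $N_t$ be the total number of rings up to time $t$. Each ring multiplies $1+\E|X|^2+\E|V|^2$ by at most $1+Ch$, so this quantity stays below $Ce^{ChN_t}$. The computations above with $b=0$ show that $H$ increases by at most $Ce^{ChN_t}$ per unit of time, and by at most $Che^{ChN_t}$ per ring. All the terms are therefore bounded by $Ce^{ChN_t}$, with a larger $C$. The expectation of this bound is bounded uniformly in $h$.

We may now apply the compensation formula for the Poisson clocks to $e^{t/6}\bH(\mu_t^h)$. With \eqref{eq:sum}, it gives
\[
\E\,\bH(\mu_t^h)\leq e^{-t/6}\bH(\mu_0)+6ne^{-M}+O(h).
\]
By \eqref{eq:equiv} and convexity of $\KL$, the unconditional law $\E\mu_t^h$ satisfies \eqref{eq:decay} up to $O(h)$.

\medskip\noindent\emph{The limit $h\to0$.}
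Declare each refreshment or jump ring active with probability $h$. The active rings form Poisson processes of rates $1$ and $\lambda$. The updates made at them do not depend on $h$, are those of the limit process, and are weakly continuous in $(x,v)$. Between active rings, the motion solves $\dd x=v\,\dd t$, $\dd v=-\nabla U_0(x)\,h\,\dd N'_t$, where $N'$ is the first clock. Since $hN'_t\to t$ locally uniformly in probability and $\nabla U_0$ is Lipschitz, Gronwall's lemma shows that this motion converges to the Hamiltonian flow. Hence $\E\mu_t^h$ converges weakly to $\mu_t$, and lower semicontinuity of $\KL$ concludes. Without jumps, the terms in $e^{-M}$ do not appear.
\end{proof}

It remains to restore the walls.

\begin{proof}[Proof of Theorem~\ref{th:hypo}]
For $\Gamma>0$, apply Theorem~\ref{th:soft} with
\[
U_0(x)=\frac{|x|^2}2+\frac\Gamma2\sum_{i\prec j}(x_i-x_j)_+^2 .
\]
Call $\pi^\Gamma$ the target, $\Phi^\Gamma$ the flow and $\mu_t^\Gamma$ the law of the process started from $\mu_0$. The penalty vanishes exactly on $K$. So, as $\Gamma\to\infty$, $\pi^\Gamma\to\pi$ in total variation and $\KL(\mu_0|\pi^\Gamma)\to\KL(\mu_0|\pi)$. Since $\KL$ is jointly lower semicontinuous, it is enough to show that $\mu_t^\Gamma\to\mu_t$ weakly.

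Let $\Phi$ be the flow with collisions. We claim that $\Phi_r^\Gamma(z_\Gamma)\to\Phi_r(z)$ if $z_\Gamma\to z$ and $z$ is generic for the time $r$. Inside $K$, both flows are the same rotation. By transversality, the time and the state at which the first wall $\{x_i=x_j\}$ is reached converge. Near that point the other penalties vanish. The components orthogonal to $e_i-e_j$ keep rotating, while $\ell=x_i-x_j$ solves $\ddot\ell=-(1+2\Gamma)\ell$ as long as $\ell>0$. After half an oscillation, of duration and amplitude $O(\Gamma^{-1/2})$, the trajectory comes back to $K$ with $\dot\ell$ reversed. In the limit this is the exchange of $v_i$ and $v_j$. The claim follows by induction over the finitely many collisions.

Now use the same Poisson times for the refreshments and the candidate jumps of all the processes, and condition on these times. After each of them, the state of the limit process has a density, so it is almost surely generic for the next time interval. The claim and the weak continuity of the updates give $\mu_t^\Gamma\to\mu_t$, by induction over the Poisson times.
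\end{proof}

\section{Simulation of the process}\label{sec:simu}

\subsection{General strategy}

We compute one linear extension by topological sorting, in $O(n^2)$ operations. We draw $n$ standard Gaussian numbers and assign them to the particles in that order, and we draw $V_0\sim\gamma$ independently. In the uniform case, the resulting law $\mu_0$ satisfies
\begin{equation}\label{eq:init0}
\KL(\mu_0|\pi)=\log e(P)\leq n\log n .
\end{equation}
In general we may assume $f_i(0)=0$, so that $|f(x)|\leq G\sum_i|x_i|$. This bound is a symmetric function of $x$. With $Z$ a standard Gaussian number, we get
\begin{equation}\label{eq:init}
\KL(\mu_0|\pi)\leq\log e(P)+nG\,\E|Z|+n\log\E e^{G|Z|}\leq n\big(\log n+(G+1)^2\big).
\end{equation}

The process is run up to a time $t_*\geq1$ by following the curves of Lemma~\ref{lem:labels}. We cut $[0,t_*]$ into \emph{windows} at the integer times and at the refreshments. To have worst-case costs, we stop and return the initial point if the number of refreshments, or of candidate jumps, exceeds three times its mean. A Poisson variable of mean $a$ exceeds $3a$ with probability at most $e^{-a}$.

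\subsection{The uniform case}

\begin{The}[Uniform sampling]\label{th:uniform}
For every partial order on $n$ elements and every $\eps\in(0,1/2)$, the algorithm returns, in $O(n^2\log(n/\eps))$ operations, a linear extension whose law is within $\eps$ of the uniform law in total variation.

Conversely, an algorithm that achieves $\eps=1/4$ for all orders must, in the worst case, inspect the matrix entries of at least $n(n-1)/8$ pairs.
\end{The}

\begin{proof}
Take $t_*=12\log(2n/\eps)$ and return the ordering of $X_{t_*}$. By Theorem~\ref{th:hypo}, \eqref{eq:init0} and Pinsker's inequality, its distance to the uniform law is at most $(e^{-t_*/6}n\log n)^{1/2}\leq\eps/2$. Early stopping adds at most $e^{-t_*}\leq\eps/2$.

There are $O(t_*)$ windows, so it suffices to process one of them in $O(n^2)$ operations. Let $r\in[0,r_1]$, with $r_1\leq1$, be the time since its beginning. Since $y_a(r)=(x_a+v_a\tan r)\cos r$, the curves cross in the same order as the lines $\theta\mapsto x_a+v_a\theta$ for $0<\theta<\tan r_1$.

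The topological sweep of Edelsbrunner and Guibas \cite{EG} lists the crossings of $n$ lines in general position in $O(n^2)$ operations, in an order that agrees with the left-to-right order along each line. We keep the crossings with abscissa in $(0,\tan r_1)$, and apply to each the rule of Lemma~\ref{lem:labels}, at constant cost. The rules attached to disjoint pairs of lines commute. The final labels are therefore the same as in chronological order.

For the converse, run an algorithm that inspects at most $Q$ pairs on the order with no relation. Pick an ordered pair $(i,j)$ of distinct elements uniformly and independently. With probability at least $1/2-Q/\binom n2$, the pair is not inspected and the output puts $j$ before $i$. On that event the same run occurs for the order whose only relation is $i\prec j$, and its output is not a linear extension. Hence $1/2-Q/\binom n2\leq1/4$.
\end{proof}

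\begin{Rem}[Finite precision]\label{rem:bits}
In the uniform case the unlabelled curves do not depend on $P$. In each window their coefficients are independent standard Gaussian numbers, obtained from the previous ones by rotations and fresh draws. Rounding errors thus only add up. The output is determined by the signs of polynomially many coordinate differences and of orientation determinants of three points $(x_a,v_a)$. Each of these is smaller than $\eta$ in absolute value with probability $O(\eta)$. Numbers with $O(\log(n/\eps))$ bits are therefore sufficient for Theorem~\ref{th:uniform}. The next two theorems are stated in the real-number model only.
\end{Rem}

\subsection{The weighted case}

\begin{The}[Weighted sampling]\label{th:weighted}
Let $G\geq1$, $\eps\in(0,1/2)$ and $L=\log(nG/\eps)$. The law $\nu$ of \eqref{eq:target} can be sampled within $\eps$ in total variation in
\[
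O\big(n^2\,G(G+L)\,L\log n\big)
\]
operations.
\end{The}

\begin{proof}
Take $t_*=M=CL$, with $C$ a large universal constant, and $\lambda=\max(4GM,C_0G^2)$. By Theorem~\ref{th:hypo}, \eqref{eq:init} and Pinsker's inequality, the law of $X_{t_*}$ is within $\eps/2$ of $\nu$. Early stopping adds at most $2e^{-t_*}\leq\eps/2$.

The jumps are simulated by thinning. Using $w\leq e^{w-1}$, $|\sigma|\leq1/4$ and $|\sigma m|\leq1/4$, we find $p_\sigma(s,w)\leq2e^{-w}$. Candidate jumps are proposed at total rate $2n\lambda$. At each of them we draw a uniform index $i$ and a standard exponential variable $w$, and we accept with probability $e^wp_{\sigma_i}(v_i,w)/2$. An accepted jump replaces one curve by a new one.

Consider a window that contains $j$ jumps. Each new curve is created in the presence of $n-1$ others. So at most $\binom n2+j(n-1)$ pairs of curves ever coexist in the window, and each pair crosses at most once. The total number of crossings is thus $O(n^2\lambda t_*)$.

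We store the curves in a list sorted by current position, each in the form $A\cos t+B\sin t$. The next crossing times of neighbouring curves are kept in a heap. A crossing or a candidate jump costs $O(\log n)$ operations, and a refreshment costs $O(n\log n)$. The total is $O(n^2\lambda t_*\log n)$.
\end{proof}

\section{Approximate counting}\label{sec:count}

We cut the order in two halves and pull them apart with a constant force. A small force is enough to make them independent, so Theorem~\ref{th:weighted} applies all along the way. The free energy difference is computed by thermodynamic integration (see \cite{GM} for this classical method).

\begin{The}[Counting]\label{th:count}
For every partial order on $n$ elements and every $\eps\in(0,1/2)$, one can compute in $O(n^3\eps^{-2}\log^{9/2}(n/\eps))$ operations a number that lies in $[e^{-\eps}e(P),e^{\eps}e(P)]$ with probability at least $3/4$.
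\end{The}

\begin{proof}
\emph{Decomposition.}
Number the elements along a linear extension. Split $\{1,\dots,n\}$ recursively into two intervals whose sizes differ by at most one, down to singletons. A directed path between two elements of an interval stays in that interval. The order induced on it is thus generated by the corresponding submatrix of the input.

For an interval $A$, let $K_A$ be the cone of the induced order and let $z(A)$ be its standard Gaussian measure. Call $A_-$ and $A_+$ the lower and upper halves of $A$. Since $z=1$ for singletons,
\begin{equation}\label{eq:tele}
\log\frac{n!}{e(P)}=\sum_A\log\frac{z(A_-)z(A_+)}{z(A)},
\end{equation}
where the sum runs over the $n-1$ intervals that are split.

\medskip\noindent\emph{One term.}
Fix such an interval $A$, of size $k$. Let $s\in\R^A$ be equal to $-1$ on $A_-$ and to $1$ on $A_+$. With $Z$ a standard Gaussian vector in $\R^A$, put
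\[
\psi(\beta)=\log\P(Z+\beta s\in K_A),\qquad B^2=2\log(16n^2/\eps).
\]
Then $\psi(0)=\log z(A)$. The constraints inside each half do not depend on $\beta$, and they hold with probability $z(A_-)z(A_+)$. Conditioning on them does not change the law of $\max_i|Z_i|$. All other constraints go from $A_-$ to $A_+$, and at $\beta=B$ they hold as soon as $\max_i|Z_i|\leq B$. This event fails with probability at most $2ke^{-B^2/2}$. Therefore
\begin{equation}\label{eq:trunc}
0\leq\log\big(z(A_-)z(A_+)\big)-\psi(B)\leq4ke^{-B^2/2}\leq\frac{\eps}{4n}.
\end{equation}

Let $\nu_\beta$ be the law of $Z+\beta s$ conditioned on $K_A$. It has the form \eqref{eq:target}, with $f_i(x)=-\beta s_ix$, so we can take $G=B$ for all $\beta\in[0,B]$. Differentiation gives
\[
\psi'(\beta)=\E_{\nu_\beta}[s\cdot X]-k\beta,\qquad \psi''(\beta)=\Var_{\nu_\beta}(s\cdot X)-k .
\]
By the Brascamp--Lieb inequality \cite{BrL}, a Gaussian law of identity covariance conditioned on a convex set has covariance at most the identity. Hence $\Var_{\nu_\beta}(s\cdot X)\leq k$ and $|\psi''|\leq k$.

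For an integer $N$, let $\beta_j=jB/N$, take independent samples $X^j\sim\nu_{\beta_j}$, and set
\[
R_A=\frac BN\sum_{j=1}^N\big(s\cdot X^j-k\beta_j\big).
\]
As an estimator of $\psi(B)-\psi(0)$, it has bias and variance both bounded by $kB^2/N$.

\medskip\noindent\emph{Total error.}
For the intervals at depth $d\geq0$, take $N=N_d=\lceil100\,(3/2)^d\,nB^2\eps^{-2}\rceil$, with all samples independent. The sizes at a given depth add up to at most $n$. So the total bias and the total variance are at most $\sum_dnB^2/N_d\leq3\eps^2/100$. By \eqref{eq:trunc}, the mean of $\sum_AR_A$ is within $\eps/2$ of \eqref{eq:tele}. By Chebyshev's inequality, $\sum_AR_A$ is within $\eps/2$ of its mean with probability at least $0.88$. We return $n!\exp(-\sum_AR_A)$.

The total number $N_{\rm tot}$ of samples is polynomial in $n/\eps$. We produce each of them by Theorem~\ref{th:weighted}, with accuracy $1/(10N_{\rm tot})$. This lowers the probability of success by at most $0.1$.

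\medskip\noindent\emph{Total cost.}
Let $L=\log(n/\eps)$. Since $B=O(\sqrt L)$, one sample for an interval of size $k$ costs $O(k^2L^{7/2})$ operations. An interval that is split at depth $d$ has size at most $2n/2^d$, so the squared sizes at that depth add up to at most $2n^2/2^d$. The total cost is
\[
O\Big(L^{7/2}\sum_{d\geq0}n^22^{-d}N_d\Big)=O\big(n^3\eps^{-2}L^{9/2}\big).\qedhere
\]
\end{proof}

\section{Supplementary material}\label{sec:supp}

This section proves Lemma~\ref{lem:free}. It is a form of the second variation estimate of \cite{Lu}, and we include the argument because we need it for laws with no regularity.

We use the following facts from optimal transport, due to Brenier and McCann; see \cite[Chapters~2 and~4]{Vil}. Between two densities $q$ and $\nu$ with finite second moments, the optimal map $T$ is the gradient of a convex function. Its distributional derivative is a measure with values in nonnegative symmetric matrices. The absolutely continuous part $\nabla T$ of this measure satisfies $q=\nu(T)\det\nabla T$, $q$-almost everywhere.

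\begin{proof}[Proof of Lemma~\ref{lem:free}]
Write $X_r=X+rV$. The joint entropy of $(X_r,V)$ equals $S(\mu)$ for all $r$. The integrand in the lemma is therefore
\[
a(r)=\E|V|^2+n\log(2\pi)-2S(\mu)+3S(q_r)-S(\nu).
\]
It is locally bounded. Indeed, $S(q_r)$ is bounded above through the second moment, and below by subadditivity of the entropy.

\medskip\noindent\emph{Reduction.}
Coupling $X_{r+h}$ with $T_r(X_r)$ gives
\[
D(r+h)\leq D(r)+hJ(r)+\tfrac12h^2\,\E|V|^2,\qquad r,h\in\R .
\]
So $D$ is semiconcave, and $D'(r+)\leq J(r)\leq D'(r-)$. This proves the first identity. It also shows that $J(t)-J(s)\leq D'(t-)-D'(s+)$. It is thus enough to prove that $D''\leq a$ in the sense of distributions.

\medskip\noindent\emph{The regular case.}
Suppose that $X=X'+\eta Z$, where $(X',V)$ is bounded, $\eta>0$, and $Z$ is an independent standard Gaussian vector. Then $q_r$ is smooth and positive. Let $u_r(x)$ and $\Theta_r(x)$ be the mean and the covariance matrix of $V$ given $X_r=x$. By Bayes' formula they are smooth, and they are bounded together with their first derivatives in $x$, locally uniformly in $r$. Moreover, $\nabla\log q_r$ grows at most linearly. Integrating the free transport equation against $1$ and $v$ gives
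\[
\partial_rq+\dv(qu)=0,\qquad q\,\alpha=-\dv(q\Theta),\qquad\text{where }\alpha=\partial_ru+(u\cdot\nabla)u .
\]
In particular, $\alpha$ grows at most linearly.

The flow of $u$ carries $q_r$ to $q_{r\pm h}$. Coupling the images of $X_r$ with $T(X_r)$, where $T=T_r$, we obtain by dominated convergence
\[
\limsup_{h\to0}\frac{D(r+h)+D(r-h)-2D(r)}{h^2}\leq\int\big(|u|^2+(x-T)\cdot\alpha\big)\,q .
\]
We integrate by parts against a smooth cutoff. The error due to the cutoff vanishes in the limit, because $x-T\in L^2(q)$ and $\Theta$ is bounded. The singular part of the derivative of $T$ contributes a nonpositive term. Since $\int(|u|^2+\tr\Theta)q=\E|V|^2$, the right-hand side is at most
\[
\E|V|^2-\int\tr(\Theta\nabla T)\,q\ \leq\ \E|V|^2-n-\int(\log\det\Theta+\log\det\nabla T)\,q .
\]
Here we used $y\geq1+\log y$ for the eigenvalues of $\Theta\nabla T$.

The change of variables formula gives $\int q\log\det\nabla T=S(\nu)-S(q)$. Gaussian laws maximize the entropy for a given covariance, so
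\[
\int q\log\det\Theta\geq2\big(S(\mu)-S(q)\big)-n\log(2\pi e).
\]
The upper limit above is therefore at most $a(r)$. As $D$ is semiconcave, the singular part of $D''$ is nonpositive, and $D''\leq a$ follows.

\medskip\noindent\emph{The general case.}
Let $(X^k,V^k)$ have the law $\mu$ conditioned on the ball of radius $k$, and let $\mu^k$ be the law of $(X^k+Z/k,V^k)$. The regular case applies to $\mu^k$.

Convolution does not decrease the entropy, and the entropy of the conditioned law tends to $S(\mu)$. Hence $\liminf_kS(\mu^k)\geq S(\mu)$. Moreover $\mu^k\to\mu$ in $W_2$. So the second moments converge, and $D^k\to D$ locally uniformly. By upper semicontinuity of the entropy under $W_2$ convergence, $\limsup_kS(q_r^k)\leq S(q_r)$.

Thus $\limsup_ka^k\leq a$, and the functions $a^k$ are locally bounded above, uniformly in $k$. We test $(D^k)''\leq a^k$ against a nonnegative smooth function with compact support, and conclude by Fatou's lemma.
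\end{proof}

\end{document}
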